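\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,mathtools}
\usepackage[a4paper,margin=25mm]{geometry}
\usepackage{enumitem,microtype}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb E}
\newcommand{\Orth}{\mathrm O}
\newcommand{\op}{\mathrm{op}}
\newcommand{\tp}{^{\mathsf T}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\ceil}[1]{\left\lceil #1\right\rceil}

\title{A subpolynomial bound for the approximate\\ degree Ramsey problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The degree Ramsey problem asks whether graphs of bounded maximum degree have Ramsey graphs of bounded maximum degree. The general upper bounds known to us are polynomial in the number $n$ of vertices. We show that the polynomial dependence disappears if an arbitrarily small fraction of the vertices may be discarded. Every $n$-vertex graph $H$ of bounded degree has a host of maximum degree $\exp(O((\log\log n)^{10}))$ in which every edge coloring with a fixed number of colors contains a monochromatic copy of all but $\varepsilon n$ vertices of $H$. We do not settle the exact problem.

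The host is a high-dimensional product of an auxiliary graph. An entropy argument finds a line of the product along which the coloring looks the same in nearby fibers. Comparing nearby fibers gives orthogonal matrices whose products around most short cycles are close to the identity. The auxiliary graph is built recursively, using routing, gap amplification and redundant copies, so that this local agreement forces a global one.
\end{abstract}

\section{Introduction}\label{sec:introduction}

Sparse graphs are easy to find in colored cliques. A graph with $n$ vertices and bounded maximum degree appears in one color in every coloring of a clique on $O(n)$ vertices~\cite{CRST}. Much less is known when the host must be sparse as well.

The \emph{degree Ramsey number} of a graph $H$ is the least maximum degree of a graph $G$ such that every $r$-coloring of $E(G)$ contains a monochromatic copy of $H$. It goes back to Burr, Erd\H{o}s and Lov\'asz~\cite{BEL}. The main question is whether it is bounded in terms of $r$ and the maximum degree $\Delta$ of $H$; see \cite{KMW,HMR,CFS}. For general $H$, the upper bounds come from the study of size-Ramsey numbers and are polynomial in $n$, such as the bound $n^{1-1/\Delta+o(1)}$ from~\cite{KRSS}. We prove a subpolynomial bound for the approximate form of the question. Throughout, $\log$ has base two.

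\begin{theorem}[Approximate degree Ramsey bound]\label{thm:main}
For all integers $\Delta\ge1$, $r\ge2$ and every $\varepsilon>0$, there is a constant $C$ with the following property. For every graph $H$ with $n\ge4$ vertices and maximum degree at most $\Delta$, there is a graph $G$ of maximum degree at most
\[
 2^{C(\log\log n)^{10}}
\]
such that every $r$-coloring of $E(G)$ contains a monochromatic copy of $H-Z$, for some set $Z$ of at most $\varepsilon n$ vertices.
\end{theorem}

The proof rests on a local-to-global theorem for orthogonal matrices. A \emph{connection of rank $m$} on a graph assigns a matrix $U_{xy}\in\Orth(m)$ to each ordered pair of adjacent vertices, with $U_{yx}=U_{xy}\tp$. We put $U_{xx}=I$ and write $\|\cdot\|$ for the Frobenius norm. The \emph{$\ell$-defect} of a vertex $x$ is the maximum of
\[
 \|U_{x_0x_1}U_{x_1x_2}\cdots U_{x_{k-1}x_k}-I\|
\]
over closed walks $x=x_0,x_1,\ldots,x_k=x$ with $k\le\ell$. A vertex set $V$ \emph{carries} a permutation $\sigma$ of $V$ if every $x\in V$ is equal or adjacent to $\sigma x$. For a function $f$ on $V$, let $\|f\|_V=(\E_{x\in V}\|f(x)\|^2)^{1/2}$.

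\begin{theorem}[Alignment]\label{thm:align}
For all integers $\Delta,m\ge1$ and every $\zeta>0$, there are positive integers $D,\ell$ and a real $\eta>0$ with the following property. Let $n=2^{2^t}$, and let $\sigma_1,\ldots,\sigma_\Delta$ be permutations of $[n]$. There is a graph $\Gamma$ of maximum degree at most $D$, with its vertices partitioned into $t+2$ levels, such that:
\begin{enumerate}[label=(\roman*)]
\item The top level is a disjoint union of copies of $[n]$, each carrying $\sigma_1,\ldots,\sigma_\Delta$.
\item Let $U$ be a connection of rank $m$ on $\Gamma$, and let $h(x)$ be an upper bound on the $\ell$-defect of $x$. Suppose that $\|h\|_Y\le\eta$ for every level $Y$. Then some copy $V$ in the top level has $\|h\|_V\le\zeta$ and admits a map $g:V\to\Orth(m)$ with
\[
 \E_{x\in V}\|U_{x,\sigma_ix}\,g(\sigma_ix)-g(x)\|^2\le\zeta^2
 \qquad(1\le i\le\Delta).
\]
\end{enumerate}
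\end{theorem}

\begin{remark}\label{rmk:main}
1. Theorem~\ref{thm:main} falls short of the original question in two ways. The set $Z$, which depends on the coloring, need not be empty, and the degree still grows with $n$.

2. The polynomial bounds use one host on $O(n)$ vertices for all $H$ at once. Such a host needs polynomial degree even for the approximate problem. Indeed, fix $\Delta\ge3$, let $n$ be even, and let the host have maximum degree $k$. There are $n^{\Delta n/2}2^{-O(n)}$ labeled $\Delta$-regular graphs $H$. Each is determined by $Z$, the edges meeting $Z$, an embedding of $H-Z$, and the host edges used by that embedding. This leaves at most $2^{O(n)}n^{\varepsilon\Delta n}n^nk^{\Delta n/2}$ possibilities, so $k=\Omega(n^{1-2/\Delta-2\varepsilon})$.

3. Letting $\varepsilon$ tend to zero slowly gives hosts of degree $n^{o(1)}$ with $|Z|=o(n)$. The exponent $10$ has not been optimized.
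\end{remark}

\subsection{Closely related work}\label{sec:related}

\paragraph{Hosts of bounded degree.}
Degree Ramsey numbers are bounded for bounded-degree trees and for cycles \cite{KMW,JMW}. Horn, Milans and R\"odl~\cite{HMR} proved this for closed blow-ups of bounded-degree trees by a fixed factor. Kam\v{c}ev, Liebenau, Wood and Yepremyan~\cite{KLWY} obtained hosts with linearly many edges for graphs of bounded degree and treewidth. They also showed that the analogous question for degeneracy has a negative answer, even for trees. The bounded-degree graphs in these results break into components of bounded size after $\varepsilon n$ vertices are deleted. For such graphs the approximate problem is solved by a disjoint union of cliques. Theorem~\ref{thm:main} has content for graphs without this property, such as expanders.

\paragraph{General graphs of bounded degree.}
Chv\'atal, R\"odl, Szemer\'edi and Trotter~\cite{CRST} combined the regularity lemma with a greedy embedding. We use their argument in Lemma~\ref{lem:embed}. Kohayakawa, R\"odl, Schacht and Szemer\'edi~\cite{KRSS} replaced the clique by a random graph on $O(n)$ vertices with edge probability $O((\log n/n)^{1/\Delta})$. The exponent has since been improved, for example by Allen and B\"ottcher~\cite{AB} and, for cubic graphs, by Dragani\'c and Petrova~\cite{DP}.

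\paragraph{Agreement and coboundary expansion.}
Theorem~\ref{thm:align} is a weak form of coboundary expansion with coefficients in $\Orth(m)$. Dinur and Meshulam~\cite{DM} related this kind of expansion, with permutation coefficients, to the stability of covering maps. Dikstein and Dinur~\cite{DD} and Bafna and Minzer~\cite{BM} used it in agreement testing. They match local lists along edges and then trivialize the resulting approximate cover. Our argument follows this outline, with eigenspaces in place of lists.

\subsection{Conceptual and technical contributions}\label{sec:contributions}

\paragraph{From colorings to connections.}
Let $\Gamma$ contain $H$, and consider a high strong power of $\Gamma$. A regularity partition of one of its cliques has bounded entropy, so it is almost independent of most coordinates. This is a standard principle for product spaces; see for instance~\cite{DKT}. It gives a copy of $\Gamma$, with its vertices blown up into fibers, on which the coloring is locally a blow-up of the coloring of one fiber. The identifications between fibers may still twist around long cycles. We record this twisting as a connection on the leading eigenspaces of the fibers, which are the spaces used in the spectral regularity lemma~\cite{Szegedy}. Once the connection is aligned, the Ramsey problem reduces to one on a single colored clique.

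\paragraph{Alignment with few levels.}
We pass from permutations of $N$ points to permutations of $N^2$ points by the classical three-stage routing of a grid~\cite{Benes}. Each such step loses a constant factor in two quantities: the error of the alignment, and the fraction of gadgets that fail. We cannot afford either loss $\log\log n$ times. The error is restored by a powering step, as in Dinur's gap amplification~\cite{Dinur}, followed by polar rounding, as in~\cite{BSS}. The failure rate is restored by redundant copies, as in the reliable circuits of von Neumann and Pippenger \cite{vN,Pippenger}. Each copy serves boundedly many users in the next level, so degrees do not accumulate.

\section{A graph that aligns connections}\label{sec:align}

We use the existence of expanders in the following form~\cite{HLW}. There are absolute constants $d,\kappa$ and, for every $N$, a list $X_N$ of $d$ permutations of $[N]$, such that every function $f$ from $[N]$ to a Euclidean space satisfies
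\begin{equation}
 \|f-\E f\|_{[N]}\le\kappa\max_{s\in X_N}\|f\circ s-f\|_{[N]}.
 \label{eq:expander}
\end{equation}
In this section, all constants implicit in $O(\cdot)$ are absolute.

Let $V$ be a copy of $[N]$. A \emph{frame} is a map $g:V\to\Orth(m)$. A \emph{transport} along a permutation $\sigma$ of $V$ is an operator on $m\times m$ matrix-valued functions of the form
\[
 (T_\sigma f)(x)=W_x\,f(\sigma x),\qquad W_x\in\Orth(m).
\]
It is an isometry for $\|\cdot\|_V$. If $V$ carries $\sigma$ in a graph with a connection, we take $W_x=U_{x,\sigma x}$ unless stated otherwise. Define the errors
\[
 e_\sigma(f)=\|T_\sigma f-f\|_V,\qquad e_X(f)=\max_{s\in X_N}e_s(f).
\]

Two lemmas prepare the construction. The first says that frames with small error on the expander are interchangeable.

\begin{lemma}\label{lem:pin}
Given transports along $\sigma$ and along the members of $X_N$, any two frames $g,g'$ satisfy
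\[
 e_\sigma(g)\le e_\sigma(g')+2\kappa\bigl(e_X(g)+e_X(g')\bigr).
\]
\end{lemma}
\begin{proof}
Put $f=(g')\tp g$. For each of the given transports we have $f\circ\pi=(T_\pi g')\tp(T_\pi g)$. Hence $\|f\circ s-f\|_V\le e_X(g)+e_X(g')$ for $s\in X_N$. By~\eqref{eq:expander},
\[
 \|f\circ\sigma-f\|_V\le2\|f-\E f\|_V\le2\kappa\bigl(e_X(g)+e_X(g')\bigr).
\]
Now compare $T_\sigma g=(T_\sigma g')(f\circ\sigma)$ with $g=g'f$.
\end{proof}

The second lemma supplies the wiring between consecutive levels. In it, requests and units are abstract objects, each having a permutation of $[N]$ as its \emph{type}.

\begin{lemma}\label{lem:wire}
Let $0<\nu<1$ and $k=\ceil{4/\nu}$. Suppose there are $R$ requests and $R$ units, and all $N!$ types occur equally often among the units. One can assign at most $k$ ordered pairs of units to each request so that:
\begin{enumerate}[label=(\roman*)]
\item a pair of types $(\rho,\rho')$ is assigned only to requests of type $\rho'\rho$;
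\item every unit occurs at most $16k$ times;
\item for every set $B$ of at most $R/8$ units, all but at most $\nu R$ requests have a pair avoiding $B$.
\end{enumerate}
\end{lemma}
\begin{proof}
For each request choose $k$ pairs independently and uniformly subject to (i). Each member of such a pair is a uniformly random unit. Thus a pair meets a fixed set of at most $R/4$ units with probability at most $1/2$. The probability that some such set meets every pair of at least $\nu R$ requests is at most $2^R2^R2^{-k\nu R}<1$. Fix a choice for which this does not happen.

At most $R/8$ units occur more than $16k$ times. Delete all pairs containing one of them. This gives (ii), and (iii) follows by adding these units to $B$.
\end{proof}

\subsection{The construction}\label{sec:construction}

Let $\theta>0$ be a sufficiently small absolute multiple of $\min\{\zeta,1\}$. Let $p\ge4$ be an integer such that $p\theta^2/m$ exceeds a sufficiently large absolute constant. Set
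\begin{equation}
 w=\max\{3(4d+4)^p,\Delta\},\quad
 \nu=\frac{\theta^2}{64mw},\quad
 k=\ceil{4/\nu},\quad
 \ell=p+3,\quad
 \eta=\frac\theta4.
 \label{eq:parameters}
\end{equation}
Write $N_i=2^{2^i}$, so that $N_i=N_{i-1}^2$ and $N_t=n$.

For $0\le i\le t$, level $i$ is a disjoint union of \emph{units}. A unit is a copy of $[N_i]$ carrying $X_{N_i}$ and one further permutation, its type. A \emph{request} to level $i$ is a subset of level $i+1$ with the same structure. Requests are issued in \emph{batches}. We build the levels from the top down, adding the edges needed to carry the permutations named below.

\paragraph{The top level.}
Level $t+1$ consists of $n!$ copies of $[n]$, which we call top units. Each carries $X_n$ and $\sigma_1,\ldots,\sigma_\Delta$. For every $i\le\Delta$, it issues a batch with a single request: the whole top unit, with type $\sigma_i$.

\paragraph{Creating the next level.}
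Suppose level $i+1$ issues $R$ requests. The number $R$ will be divisible by $N_i!$. Let level $i$ consist of $R$ units, with all types equally frequent, and apply Lemma~\ref{lem:wire}. Join each request to both units of each of its pairs by the perfect matchings that identify these copies of $[N_i]$.

\paragraph{The requests of a unit.}
Units of level $0$ issue no requests. Let $M$ be a unit of type $\pi$ at level $i$, where $1\le i\le t$. Put $N=N_{i-1}$ and view $M$ as the grid $[N]\times[N]$. Let every row and every column carry $X_N$.

Form an alphabet of $4d+4$ letters: the $d+1$ permutations consisting of $X_{N_i}$ and $\pi$, their inverses, and $2d+2$ copies of the identity. For each word $(\pi_1,\ldots,\pi_p)$ in this alphabet, fix a factorization
\begin{equation}
 \pi_p\cdots\pi_1=\alpha_3\alpha_2\alpha_1,
 \label{eq:route}
\end{equation}
where $\alpha_1,\alpha_3$ preserve each row and $\alpha_2$ preserves each column.

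To obtain it, represent each point by an edge from its initial row to its target row. This gives an $N$-regular bipartite multigraph, which has a proper edge coloring with colors $[N]$ by K\H{o}nig's theorem. Move each point first to the column given by its color, then to its target row, and then to its target column.

Let $M$ carry all these factors. Each factor gives one batch. Its requests are the $N$ rows, or the $N$ columns, and their types are the restrictions of the factor.

\medskip
All units of one level issue equally many requests, so the required divisibility is inherited by each new level. A unit issues at most $w$ batches. These have equally many requests, and each batch partitions the unit into equal parts. A vertex has at most $2(3d+1+w)$ neighbors in its own unit, $2kw$ in the level below, and $16k$ in the level above. Let $D$ be the sum of these three numbers.

\subsection{From $N$ points to $N^2$ points}\label{sec:step}

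Fix $U$ and $h$ as in Theorem~\ref{thm:align}. For a request or a non-top unit $S$ of type $\sigma$, put
\[
 \varphi(S)=\min_g\max\{e_X(g),e_\sigma(g)\},
\]
where $g$ ranges over frames on $S$. Always $\varphi(S)\le2\sqrt m$. A non-top unit $M$ is \emph{good} if $\varphi(M)\le\theta$. A request is \emph{served} if both units in one of its pairs are good.

\begin{lemma}\label{lem:serve}
Every served request $S$ satisfies $\varphi(S)=O(\theta+\|h\|_S)$.
\end{lemma}
\begin{proof}
Let the good units be $M,M'$, with types $\rho,\rho'$, so that $S$ has type $\sigma=\rho'\rho$. Write $x_M$ for the vertex of $M$ matched to $x\in S$. Take an optimal frame $g_M$ on $M$, and define a frame on $S$ by
\[
 g(x)=U_{x,x_M}\,g_M(x_M).
\]
The closed walks $x,sx,(sx)_M,x_M,x$ show that $e_X(g)\le\theta+\|h\|_S$. Define a transport $T_\rho$ on $S$ by multiplying the matrices along the walk $x,x_M,(\rho x)_M,\rho x$. Then $e_\rho(g)\le\theta$.

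Define $g'$ and $T_{\rho'}$ in the same way from $M'$. Lemma~\ref{lem:pin} gives $e_{\rho'}(g)=O(\theta+\|h\|_S)$. The walk defining $T_\rho T_{\rho'}$ at $x$ ends at $\sigma x$. Returning to $x$ closes it in at most seven steps, and $\ell\ge7$. Consequently,
\[
 e_\sigma(g)\le\|h\|_S+\|T_\rho T_{\rho'}g-g\|_S
 \le\|h\|_S+e_\rho(g)+e_{\rho'}(g).\qedhere
\]
\end{proof}

Call a unit $M$ above level $0$ \emph{well supplied} if $\|h\|_M\le\theta$ and at most a $\theta^2/(4mw)$ fraction of its requests are unserved. In each of its batches, at most a $\theta^2/(4m)$ fraction are then unserved. Lemma~\ref{lem:serve} and the bound $\varphi\le2\sqrt m$ give
\begin{equation}
 \E_{S\in\mathcal S}\,\varphi(S)^2=O(\theta^2)
 \qquad\text{for every batch $\mathcal S$ of $M$.}
 \label{eq:batch}
\end{equation}
It is essential that the constant here does not depend on $p$.

\begin{lemma}[Squaring lemma]\label{lem:square}
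Every well supplied unit $M$ at a level $1\le i\le t$ is good.
\end{lemma}
\begin{proof}
Put $N=N_{i-1}$. Write points of $M$ as $(y,z)$, where $y$ is the row. For $s\in X_N$, call $(y,z)\mapsto(y,sz)$ a horizontal generator and $(y,z)\mapsto(sy,z)$ a vertical generator.

\medskip\noindent\textit{A frame on the grid.}
Combine optimal frames for the requests in one batch of rows. By~\eqref{eq:batch}, this gives a frame $g$ on $M$ with error $O(\theta)$ on every horizontal generator. One batch of columns likewise gives a frame $g'$ with error $O(\theta)$ on every vertical generator. For $s\in X_N$, put
\[
 f_s(y,z)=g(y,z)\tp\,U_{(y,z),(sy,z)}\,g(sy,z).
\]
For $s'\in X_N$, consider the closed walk $(y,z),(y,s'z),(sy,s'z),(sy,z),(y,z)$. It bounds $\|f_s(y,s'z)-f_s(y,z)\|$ by $h(y,z)$ plus the errors of $g$ on its two horizontal steps. Applying~\eqref{eq:expander} in every row yields
\[
 \E_{y,z,z_0}\|f_s(y,z)-f_s(y,z_0)\|^2=O(\theta^2).
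\]
By averaging, fix a column $z_0$ for which this bound holds for all $d$ choices of $s$, and on which $e_X(g')=O(\theta)$.

Multiply $g$ on the right, throughout row $y$, by the constant $c_y=g(y,z_0)\tp g'(y,z_0)$. Horizontal errors are unchanged. The function $f_s$ becomes $c_y\tp f_sc_{sy}$, so the displayed bound is unchanged too. Now $g=g'$ on column $z_0$, which gives $\E_y\|f_s(y,z_0)-I\|^2=O(\theta^2)$. Hence $\|f_s-I\|_M=O(\theta)$. The new $g$ thus has error $O(\theta)$ on all horizontal and vertical generators.

\medskip\noindent\textit{Long words.}
Let $\alpha$ be any factor in~\eqref{eq:route}. On each request in its batch, apply Lemma~\ref{lem:pin} to $g$ and an optimal frame of that request. Averaging squares and using~\eqref{eq:batch}, we get $e_\alpha(g)=O(\theta)$. The two sides of~\eqref{eq:route} form a closed walk of length at most $p+3=\ell$ at every point. Therefore every word satisfies
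\begin{equation}
 \|T_{\pi_1}\cdots T_{\pi_p}g-g\|_M
 \le\|h\|_M+\sum_{b=1}^3e_{\alpha_b}(g)=O(\theta).
 \label{eq:words}
\end{equation}

\medskip\noindent\textit{Reducing the error.}
Let $A$ be the average of the transports along the $4d+4$ letters, and let $f=A^pg$. By~\eqref{eq:words}, $\|f-g\|_M=O(\theta)$. Since $T_{\sigma^{-1}}$ is the adjoint of $T_\sigma$ and half the letters are identities, $A$ is self-adjoint with spectrum in $[0,1]$. On this interval $(1-\lambda)\lambda^{2p}\le1/(2p)$. With $\sigma$ ranging over $X_{N_i}$ and the type of $M$, it follows that
\[
 \frac1{4d+4}\sum_\sigma e_\sigma(f)^2
 =\langle(I-A)f,f\rangle
 \le\frac{\|g\|_M^2}{2p}=\frac m{2p}.
\]
So each of these errors is $O(\sqrt{m/p})$.

\medskip\noindent\textit{Rounding to a frame.}
Each $f(x)$ is an average of orthogonal matrices, so it has operator norm at most one. Put $\Theta=f\tp f$ and $\bar\Theta=\E\Theta$. We have $\|\Theta\circ s-\Theta\|_M\le2e_s(f)$ for $s\in X_{N_i}$. Thus $\|\Theta-\bar\Theta\|_M=O(\sqrt{m/p})$ by~\eqref{eq:expander}. Also
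\[
 \|\bar\Theta-I\|\le2\|f-g\|_M\le\tfrac12
\]
by the choice of $\theta$.

The function $f'=f\bar\Theta^{-1/2}$ therefore has errors $O(\sqrt{m/p})$, and $\|(f')\tp f'-I\|_M=O(\sqrt{m/p})$. By the singular value decomposition, every square matrix $F$ is within $\|F\tp F-I\|$ of an orthogonal matrix. Replacing each $f'(x)$ by a nearest orthogonal matrix gives a frame with errors $O(\sqrt{m/p})$. These are at most $\theta$ by the choice of $p$.
\end{proof}

\subsection{Finishing the proof}

\begin{proof}[Proof of Theorem~\ref{thm:align}]
We show by induction that at most one eighth of the units of level $i$ fail to be good, for $0\le i\le t$. A unit of level $0$ is a single edge $xy$. The frame $g(x)=I$, $g(y)=U_{yx}$ has error zero.

Suppose the claim holds at level $i$. By Lemma~\ref{lem:wire}, at most a $\nu$ fraction of the requests from level $i+1$ are unserved. By Markov's inequality and~\eqref{eq:parameters}, the fraction of units of level $i+1$ that are not well supplied is at most
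\[
 \frac{\eta^2}{\theta^2}+\frac{4mw\nu}{\theta^2}=\frac18.
\]
For $i<t$, Lemma~\ref{lem:square} completes the induction step.

For $i=t$, we obtain a well supplied top unit $V$. It has $\|h\|_V\le\theta\le\zeta$. By~\eqref{eq:batch}, for each $b\le\Delta$ there is a frame $g_b$ on $V$ with error $O(\theta)$ on $X_n$ and on $\sigma_b$. By Lemma~\ref{lem:pin}, the single frame $g_1$ has error $O(\theta)\le\zeta$ on every $\sigma_b$.
\end{proof}

\section{A host of subpolynomial degree}\label{sec:host}

\subsection{A first attempt and the plan}\label{sec:attempt}

The obvious host replaces each vertex of $H$ by a clique on a set $\Omega$, and each edge by a complete bipartite graph. This fails, because different bipartite graphs may be colored in unrelated ways. It does work when all of them resemble one colored clique.

To make this precise, define the \emph{matrix} of a relation on $\Omega$ to have entry $1/|\Omega|$ on the pairs of the relation and $0$ elsewhere. In any colored clique, give the pairs $(u,u)$ color $1$. The matrices $A^1,\ldots,A^r$ of the color classes are then symmetric, and $\sum_c\|A^c\|^2=1$.

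\begin{lemma}\label{lem:embed}
There are $\delta\in(0,1)$ and $q$, depending only on $\Delta$ and $r$, such that every $r$-colored clique $\Omega$ with $|\Omega|\ge q$ has a color $c$ with the following property. Let $F$ have maximum degree at most $\Delta$. For each edge $xy$ of $F$, let $E_{xy}$ be a relation on $\Omega$, with transpose $E_{yx}$, whose matrix is within $\delta$ of $A^c$ in operator norm. Then there are $v_x\in\Omega$ with $(v_x,v_y)\in E_{xy}$ for all edges $xy$.
\end{lemma}
\begin{proof}
This is the argument of~\cite{CRST}. Put $\rho=(2r)^{-\Delta}/(\Delta+1)\le1/(4r)$. Apply the multicolor regularity lemma~\cite{KS}, and then Tur\'an's and Ramsey's theorems to the reduced graph. For suitable $q$ and $c_0>0$ depending only on $\Delta,r$, we obtain a color $c$ and disjoint sets $\Omega_1,\ldots,\Omega_{\Delta+1}$ of size at least $c_0|\Omega|$. Every two of these sets form a $\rho$-regular pair of density at least $1/r$ in color $c$.

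Take $\delta=c_0\rho/(4r)$. Let $S,S'$ be subsets of two different $\Omega_i$, each of relative size at least $\rho$. The numbers of pairs in $S\times S'$ that have color $c$ and that belong to $E_{xy}$ differ by at most
\[
 \delta|\Omega|\sqrt{|S||S'|}\le|S||S'|/(4r).
\]
Hence $E_{xy}$ has density at least $1/(2r)$ on $S\times S'$.

Assign the vertices of $F$ to the sets $\Omega_i$ by a proper coloring, and choose the $v_x$ one at a time. We maintain that an unchosen vertex with $b$ chosen neighbors retains at least a $(2r)^{-b}$ fraction of its set as candidates. When choosing $v_x$, each unchosen neighbor rules out less than a $\rho$ fraction of the set of $x$, by the density bound. Since $\Delta\rho<(2r)^{-\Delta}$, a candidate remains.
\end{proof}

We will find such a blow-up of most of $H$ inside a larger host. Section~\ref{sec:uniform} makes the bipartite graphs resemble each other locally. Section~\ref{sec:connection} encodes these resemblances as a connection, to which Theorem~\ref{thm:align} can be applied.

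\subsection{The host and its uniform directions}\label{sec:uniform}

Let $\Gamma$ be a graph and $\ell,j$ positive integers. Write $B(x)$ for the ball of radius $\ell$ around $x$ in $\Gamma$, and suppose that all these balls have at most $b$ vertices. The host $G$ has vertex set $V(\Gamma)^j\times[q]$. Two distinct vertices are adjacent if, in each of the first $j$ coordinates, they are at distance at most $2\ell$ in $\Gamma$. Thus
\begin{equation}
 \Delta(G)\le q\,b^{2j}.
 \label{eq:degree}
\end{equation}

Fix an $r$-coloring of $E(G)$. A \emph{line} consists of a direction $i\in[j]$ and vertices $x_l\in V(\Gamma)$ for $l\ne i$. Given a line, put
\[
 \Omega=\prod_{l\ne i}B(x_l)\times[q].
\]
Write $(y,u)$ for the vertex of $G$ with $i$-th coordinate $y$ and remaining coordinates $u\in\Omega$. The clique $\{y\}\times\Omega$ is the \emph{fiber} of $y$. For $y,z$ at distance at most $2\ell$, let $A^c_{yz}$ be the matrix of the relation ``the pair $(y,u),(z,v)$ has color $c$''.

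A vertex $x$ of $\Gamma$ is \emph{$\xi$-uniform} on the line if there are permutation matrices $P_y$, for $y\in B(x)$, with $P_x=I$ and
\begin{equation}
 \|A^c_{yz}-P_yA^c_{xx}P_z\tp\|_\op\le\xi
 \qquad\text{for all $y,z\in B(x)$ and all $c$.}
 \label{eq:uniform}
\end{equation}

\begin{lemma}\label{lem:uniform}
There is $C_0=C_0(b,r)$ such that the following holds for $0<\xi<1$ and every $(x_1,\ldots,x_j)\in V(\Gamma)^j$. For all but at most $C_0\xi^{-9}$ directions $i$, the vertex $x_i$ is $\xi$-uniform on the line given by $i$ and $(x_l)_{l\ne i}$.
\end{lemma}
\begin{proof}
Put $\alpha=\xi^2/(200b)$. The box $\mathcal B=\prod_lB(x_l)\times[q]$ is a clique of $G$. Let $A^c$ be its color matrices.

\medskip\noindent\textit{A partition of the box.}
Let $\Pi^c$ project onto the eigenvectors of $A^c$ whose eigenvalues exceed $\alpha$ in absolute value. Its rank is at most $\alpha^{-2}$. The rows of $\sqrt{|\mathcal B|}\,A^c\Pi^c$ lie in the unit ball of its range, and this ball can be divided into at most $(3/\alpha)^{\alpha^{-2}}$ cells of diameter at most $2\alpha$. Partition $\mathcal B$ according to the cells containing these rows, for all colors at once. The number $J$ of parts satisfies $\ln J\le r\alpha^{-2}\ln(3/\alpha)$.

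Let $E$ be the operator that averages over each part. Then $\|(I-E)A^c\Pi^c\|\le2\alpha$ and $\|A^c(I-\Pi^c)\|_\op\le\alpha$. Hence $\|(I-E)A^c\|_\op\le3\alpha$, and by symmetry
\begin{equation}
 \|A^c-EA^cE\|_\op\le6\alpha.
 \label{eq:weak}
\end{equation}
The entries of $EA^cE$ lie in $[0,1/|\mathcal B|]$ and depend only on the two parts involved.

\medskip\noindent\textit{Most directions carry little information.}
Choose a uniform point of $\mathcal B$. Let $y_1,\ldots,y_j$ be its first $j$ coordinates and $Y$ its part. The coordinates are independent, so the mutual informations, in natural units, satisfy
\[
 \sum_iI(Y;y_i)\le I(Y;y_1,\ldots,y_j)\le\ln J.
\]
Thus all but $\alpha^{-2}\ln J\le C_0\xi^{-9}$ directions have $I(Y;y_i)\le\alpha^2$. Fix such an $i$, and write $x=x_i$.

By Pinsker's and Jensen's inequalities, the total variation distance between the law of $Y$ given $y_i=y$ and the law of $Y$ is at most $\alpha$ on average over $y\in B(x)$. It is therefore at most $b\alpha$ for every $y$. So some bijection from the fiber of $x$ to the fiber of $y$ preserves the part of all but a $2b\alpha$ fraction of the points. Let $P_y$ be its permutation matrix, with $P_x=I$.

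Let $\widetilde A^c_{yz}$ be the $(y,z)$ block of $EA^cE$, multiplied by $|B(x)|$. By~\eqref{eq:weak}, it is within $6b\alpha$ of $A^c_{yz}$ in operator norm. The matrices $\widetilde A^c_{yz}$ and $P_y\widetilde A^c_{xx}P_z\tp$ differ in at most a $4b\alpha$ fraction of their entries, each time by at most $1/|\Omega|$. The left side of~\eqref{eq:uniform} is therefore at most $12b\alpha+2\sqrt{b\alpha}\le\xi$.
\end{proof}

\subsection{From a coloring to a connection}\label{sec:connection}

Put $\tau_0=\delta^2/128$ and $m=\ceil{1/\tau_0}$. From now on, implicit constants depend only on $\Delta$ and $r$ unless stated otherwise. Matrix error terms are measured in operator norm. For matrices with $m$ columns, this is equivalent to the Frobenius norm up to such a constant.

Fix a line and a threshold $\tau\in[\tau_0,2\tau_0]$. Define
\[
 K_{yz}=\sum_cA^c_{yy}A^c_{yz}.
\]
The matrix $K_{yy}$ is positive semidefinite with trace one. Let $\Pi_y$ project onto its eigenvectors with eigenvalue greater than $\tau$. The rank $k_y$ of $\Pi_y$ is at most $m$. Let $\Phi_y$ be an $|\Omega|\times m$ matrix whose first $k_y$ columns are an orthonormal basis of the range of $\Pi_y$, and whose other columns are zero.

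Since $(A^c_{yy})^2\preceq K_{yy}$, we have $\|A^c_{yy}(I-\Pi_y)\|_\op\le\sqrt\tau$. Consequently,
\begin{equation}
 \|A^c_{yy}-\Pi_yA^c_{yy}\Pi_y\|_\op\le2\sqrt\tau\le\delta/4.
 \label{eq:truncate}
\end{equation}

Let $0<\gamma<1$, $0<\omega<1/(4r)$ and $\xi=\omega\gamma$. Call $x$ \emph{regular} if it is $\xi$-uniform and $K_{xx}$ has no eigenvalue within $\gamma$ of $\tau$.

\begin{lemma}\label{lem:connection}
There is a connection $U$ of rank $m$ on $\Gamma$ with the following property. For every regular $x$, with $P_y$ as in~\eqref{eq:uniform}, there are $Q_y\in\Orth(m)$, for $y\in B(x)$, such that $Q_x=I$ and
\begin{equation}
 \Phi_y=P_y\Phi_xQ_y+O(\omega),\qquad
 U_{yz}=Q_y\tp Q_z+O(\omega)
 \label{eq:local}
\end{equation}
for all vertices $y$ and edges $yz$ in $B(x)$. In particular, the $\ell$-defect of $x$ is at most $C_1\ell\omega$, where $C_1=C_1(\Delta,r)$.
\end{lemma}
\begin{proof}
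Define
\[
 Y_{yz}=\Phi_y\tp K_{yz}\Phi_z+(I-\Phi_y\tp\Phi_y).
\]
The symmetric matrix $Y_{yy}$ has spectrum in $[\tau_0,1]$. Orient each edge of $\Gamma$ arbitrarily. For an edge oriented from $y$ to $z$, let $U_{yz}$ be an orthogonal matrix nearest to $Y_{yy}^{-1}Y_{yz}$, and put $U_{zy}=U_{yz}\tp$. This definition does not refer to any center $x$.

Now let $x$ be regular and $y,z\in B(x)$. By~\eqref{eq:uniform},
\[
 \|K_{yz}-P_yK_{xx}P_z\tp\|_\op\le2r\xi<\gamma/2.
\]
Apply this with $z=y$. Weyl's inequality gives $k_y=k_x$. The spectrum of $K_{xx}$ stays at distance $\gamma$ from $\tau$, so the Davis--Kahan perturbation bound~\cite{DK} gives
\[
 \|\Pi_y-P_y\Pi_xP_y\tp\|_\op=O(\xi/\gamma)=O(\omega).
\]
Put $F_y=\Phi_x\tp P_y\tp\Phi_y$. Since $\Pi_x=\Phi_x\Phi_x\tp$, we obtain
\[
 \Phi_y=P_y\Phi_xF_y+O(\omega),\qquad
 F_y\tp F_y=\Phi_y\tp\Phi_y+O(\omega).
\]
The matrix $F_y$ vanishes outside its upper left $k_x\times k_x$ block, and that block is within $O(\omega)$ of an orthogonal matrix. Complete this orthogonal matrix by an identity block to obtain $Q_y\in\Orth(m)$, taking $Q_x=I$. This proves the first estimate in~\eqref{eq:local}.

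The block form gives $Q_y\tp(I-\Phi_x\tp\Phi_x)Q_z=I-\Phi_y\tp\Phi_y$. Hence $Y_{yz}=Q_y\tp Y_{xx}Q_z+O(\omega)$, and so $Y_{yy}^{-1}Y_{yz}=Q_y\tp Q_z+O(\omega)$. The second estimate follows for both orientations of an edge.

Finally, a closed walk of length at most $\ell$ at $x$ stays in $B(x)$, and the matrices $Q_y\tp Q_z$ along it multiply to $I$.
\end{proof}

Let $g$ be a frame on a set $V\subseteq V(\Gamma)$. For $x\in V$, put
\[
 \Psi_x=\Phi_x\,g(x),\qquad \Lambda^c_x=\Psi_x\tp A^c_{xx}\Psi_x.
\]
Then $\Psi_x\Lambda^c_x\Psi_x\tp=\Pi_xA^c_{xx}\Pi_x$. We compare fibers by the pseudometric
\[
 \dist(x,y)=\min_P\|\Psi_y-P\Psi_x\|+\sum_c\|\Lambda^c_y-\Lambda^c_x\|,
\]
where $P$ ranges over permutation matrices. Its values are $O(1)$. For equal or adjacent $x,y\in V$, write $e(x,y)=\|U_{xy}g(y)-g(x)\|$.

\begin{lemma}\label{lem:profile}
\leavevmode
\begin{enumerate}[label=(\roman*)]
\item If $x\in V$ is regular and $y\in V$ is equal or adjacent to $x$, then $\dist(x,y)=O(\omega+e(x,y))$, and for every $c$,
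\[
 \|A^c_{xy}-\Psi_x\Lambda^c_x\Psi_y\tp\|_\op\le\delta/4+O(\omega+e(x,y)).
\]
\item For every $a>0$, the set $V$ can be divided into at most $J(a)$ classes of diameter at most $a$, where $J(a)$ depends only on $a,\Delta,r$.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) By~\eqref{eq:local}, $\Psi_y=P_y\Phi_xU_{xy}g(y)+O(\omega)=P_y\Psi_x+O(\omega+e(x,y))$. Together with~\eqref{eq:uniform}, this gives $\Lambda^c_y=\Lambda^c_x+O(\omega+e(x,y))$, proving the first claim. For the second, use $A^c_{xy}=A^c_{xx}P_y\tp+O(\omega)$ and~\eqref{eq:truncate}.

(ii) The entries of $K_{xx}$ lie in $[0,1/|\Omega|]$. A unit eigenvector with eigenvalue greater than $\tau_0$ therefore has entries of absolute value at most $1/(\tau_0\sqrt{|\Omega|})$. So the rows of $\sqrt{|\Omega|}\,\Psi_x$ lie in the ball of radius $\sqrt m/\tau_0$ in $\mathbb R^m$. Divide this ball into boundedly many cells of diameter at most $a/4$.

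Classify $x$ by the proportion of its rows in each cell and by the entries of the matrices $\Lambda^c_x$, which lie in $[-1,1]$. Round all these numbers to a sufficiently fine precision depending only on $a,\Delta,r$. For $x,y$ in one class, a permutation matches all but an arbitrarily small fraction of the rows within cells. The quantity $\|\Psi_y-P\Psi_x\|^2$ is the mean squared distance between matched scaled rows. A fine enough precision thus gives $\dist(x,y)\le a$.
\end{proof}

\subsection{Finishing the proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We may assume that $n=2^{2^t}$. In general, let $n'\le n^2$ be the least number of this form with $n'\ge n$. Apply the special case, with $\varepsilon/2$, to $\lfloor n'/n\rfloor$ disjoint copies of $H$ padded by isolated vertices. The copies cover at least $n'/2$ vertices, so one of them loses at most $\varepsilon n$ vertices.

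\medskip\noindent\textit{Parameters and degree.}
By Vizing's theorem, $E(H)$ is a union of $\Delta+1$ matchings, which we regard as involutions of $[n]$. Let $\Sigma$ be the list of these involutions together with $X_n$.

Choose $a>0$ sufficiently small in terms of $\Delta,r$. Then choose $0<\zeta\le a$ sufficiently small in terms of $a,\Delta,r,\varepsilon$. Apply Theorem~\ref{thm:align} to the $\Delta+1+d$ permutations in $\Sigma$, with $m$ and $\zeta$. It gives constants $D,\ell,\eta$ and a graph $\Gamma$ with $L=t+2$ levels. Put $b=(D+1)^\ell$. Choose constants $0<\omega<\min\{\zeta,1/(4r)\}$ and $0<\beta<1$ with
\begin{equation}
 (C_1\ell\omega)^2+4m\beta\le\eta^2.
 \label{eq:eta}
\end{equation}
None of these constants depends on $n$. Finally, set
\[
 \gamma=\frac{\beta\tau_0^2}{8L},\qquad
 \xi=\omega\gamma,\qquad
 j=\ceil{\frac{2LC_0\xi^{-9}}\beta}.
\]
Let $G$ be the host of Section~\ref{sec:uniform}. Since $j=O_{\Delta,r,\varepsilon}(L^{10})$ and $L=\log\log n+2$, the degree bound follows from~\eqref{eq:degree}.

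\medskip\noindent\textit{Choosing a line and a threshold.}
Fix an $r$-coloring of $E(G)$. Let $\mu$ be the distribution on $V(\Gamma)$ that picks a uniform level and then a uniform vertex of that level. Sample $x_1,\ldots,x_j$ independently from $\mu$, and pick a uniform direction. By Lemma~\ref{lem:uniform} and averaging, on some line the vertices that are not $\xi$-uniform have $\mu$-measure at most
\[
 C_0\xi^{-9}/j\le\beta/(2L).
\]
Fix this line.

Next pick $\tau$ uniformly in $[\tau_0,2\tau_0]$. Each $K_{xx}$ has at most $2/\tau_0$ eigenvalues of size at least $\tau_0/2$, and $\gamma\le\tau_0/2$. The probability that it has an eigenvalue within $\gamma$ of $\tau$ is therefore at most $4\gamma/\tau_0^2=\beta/(2L)$. So we can fix $\tau$ such that the irregular vertices have $\mu$-measure at most $\beta/L$. They then form at most a $\beta$ fraction of every level.

\medskip\noindent\textit{Aligning the fibers.}
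Take the connection from Lemma~\ref{lem:connection}. Put $h(x)=C_1\ell\omega$ for regular $x$, and $h(x)=2\sqrt m$ otherwise. This bounds the $\ell$-defect everywhere, and~\eqref{eq:eta} gives $\|h\|_Y\le\eta$ on each level $Y$. Theorem~\ref{thm:align} provides a copy $V$ of $[n]$ carrying $\Sigma$, and a frame $g$ on $V$, such that
\begin{equation}
 \E_{x\in V}\,e(x,\sigma x)^2\le\zeta^2\qquad(\sigma\in\Sigma).
 \label{eq:aligned}
\end{equation}
Since $\|h\|_V\le\zeta$, at most a $\zeta^2$ fraction of $V$ is irregular. We identify $V$ with $V(H)$.

Choose $x_0$ in a largest class of Lemma~\ref{lem:profile}(ii), and put
\[
 f(x)=\max\{\dist(x,x_0)-a,0\}.
\]
For $s\in X_n$, we have $|f(sx)-f(x)|\le\dist(x,sx)$. Lemma~\ref{lem:profile}(i) and~\eqref{eq:aligned} therefore give $\|f\circ s-f\|_V=O(\zeta)$. By~\eqref{eq:expander}, $\|f-\E f\|_V=O(\zeta)$. As $f$ vanishes on at least a $1/J(a)$ fraction of $V$, it follows that $\|f\|_V=O(\zeta\sqrt{J(a)})$.

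Let $Z$ consist of the vertices $x\in V$ that are irregular, or have $\dist(x,x_0)>2a$, or have a neighbor $y$ in $H$ with $e(x,y)>a$. Markov's inequality gives
\[
 \frac{|Z|}n\le\zeta^2+O\!\left(\frac{J(a)\zeta^2}{a^2}\right)+\frac{(\Delta+1)\zeta^2}{a^2}\le\varepsilon,
\]
by the choice of $\zeta$.

\medskip\noindent\textit{The monochromatic copy.}
For $x\in V\setminus Z$, choose a permutation matrix $R_x$ with $\|\Psi_x-R_x\Psi_{x_0}\|\le2a$. Let $xy$ be an edge of $H-Z$ and $c$ a color. By Lemma~\ref{lem:profile}(i), the matrix $A^c_{xy}$ is within $\delta/4+O(a)$ of
\[
 \Psi_x\Lambda^c_x\Psi_y\tp
 =R_x\Psi_{x_0}\Lambda^c_{x_0}\Psi_{x_0}\tp R_y\tp+O(a).
\]
Applying~\eqref{eq:truncate} at $x_0$, we conclude that
\[
 \|R_x\tp A^c_{xy}R_y-A^c_{x_0x_0}\|_\op\le\delta/2+O(a)\le\delta,
\]
by the choice of $a$.

Relabel the fiber of each $x\in V\setminus Z$ by $R_x$. In every color, the bipartite graph between the fibers of any edge of $H-Z$ is now within $\delta$ of the same color class in the fiber of $x_0$. Since $|\Omega|\ge q$, Lemma~\ref{lem:embed} gives a color $c$ and one vertex in each of these fibers such that all edges of $H-Z$ receive color $c$. The fibers are disjoint, so these vertices form a monochromatic copy of $H-Z$ in $G$.
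\end{proof}

\section*{Declaration of AI usage}

This article, including its proofs, was produced by an AI system. It has not been independently refereed.

\end{document}
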